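\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\baire}{\mathbb{N}^{\mathbb{N}}}
\newcommand{\ram}{[\mathbb{N}]^{\mathbb{N}}}
\newcommand{\pow}{\mathcal{P}(\mathbb{N})}
\newcommand{\Ed}{E_{2,3}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bP}{\mathbf{\Pi}}

\begin{document}

\title{The complexity of hypersmoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 03E15; Secondary 05D10, 37B05}
\keywords{$\Sigma^1_2$-complete, hypersmooth, Borel reducibility, commuting functions, non-dominating set, antibasis}

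\begin{abstract}
We prove that hypersmoothness, that is, Borel reducibility to $E_1$, is a $\bS^1_2$-complete property of Borel equivalence relations. This holds already for the relations that two fixed commuting continuous maps generate on the invariant compact subsets of the Cantor space. Hence no simple family of obstructions characterizes hypersmoothness. We also show that hypersmoothness is not effective and is not preserved by smooth disjoint unions.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ and $F$ be Borel equivalence relations on Polish spaces. A \emph{reduction} of $E$ to $F$ is a map $\varphi$ with $xEy\iff\varphi(x)F\varphi(y)$, and we write $E\leq_B F$ if there is a Borel one. The relation $E$ is \emph{smooth} if it is Borel reducible to equality on a Polish space. It is \emph{hypersmooth} if it is the union of an increasing sequence of smooth Borel equivalence relations. Equivalently, $E\leq_B E_1$, where $E_1$ is eventual equality of sequences of reals \cite{KL}. The hypersmooth relations with countable classes are exactly the \emph{hyperfinite} ones \cite{DJK}.

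Smoothness is easy to recognize. Harrington, Kechris and Louveau \cite{HKL} proved that $E$ fails to be smooth if and only if $E_0\leq_B E$, where $E_0$ is eventual equality of binary sequences. They also proved that a smooth $\Delta^1_1$ relation has a $\Delta^1_1$ reduction to equality, so that the codes of smooth relations form a $\bP^1_1$ set. One level higher, Kechris and Louveau \cite{KL} showed that a hypersmooth relation is either reducible to $E_0$ or bireducible with $E_1$. This classifies the hypersmooth relations, but does not tell us which relations are hypersmooth.

\begin{question}\label{q:main}
\leavevmode
\begin{enumerate}
\item How complicated is the set of hypersmooth Borel equivalence relations? Is it $\bP^1_1$, or is the obvious upper bound $\bS^1_2$ sharp?
\item Does every hypersmooth $\Delta^1_1$ equivalence relation have a $\Delta^1_1$ reduction to $E_1$?
\item Do the non-hypersmooth relations have a simple (say, countable) basis under $\leq_B$?
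\end{enumerate}
\end{question}

For relations with countable classes, (1) and (2) are well-known open problems, the second going back to Dougherty, Jackson and Kechris \cite{DJK}. Adams and Kechris \cite{AK} showed that $\leq_B$ is $\bS^1_2$-complete when both sides are allowed to vary. For the fixed target $E_0$, the best result that we know is conditional. Frisch, Shinko and Vidny\'anszky \cite{FSV} proved that hyperfiniteness is $\bS^1_2$-complete, provided that some increasing union of hyperfinite relations is not hyperfinite. Their proof makes essential use of the countability of the classes.

For arbitrary classes, the natural test cases are the relations generated by commuting functions. A single Borel function generates a hypersmooth relation \cite{DJK}, and so do finitely many commuting bounded-to-one Borel functions, by work of Shinko, Weilacher and Yu \cite{SWY}. On the other hand, Bursics, Imolay-Kocsis, Lyons and Vidny\'anszky \cite{BILV} have recently used Borel cohomology to show that two commuting Borel functions can generate a relation that is not hypersmooth.

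As far as we know, Question \ref{q:main} has remained open. We answer all three parts, using one concrete pair of maps. For a finite or infinite set $x\subseteq\N$ let $x(1)<x(2)<\dots$ be its elements, and for $d\geq1$ define the \emph{dilate}
\[x^{[d]}=\{x(d),x(2d),x(3d),\dots\}.\]
The maps $x\mapsto x^{[2]}$ and $x\mapsto x^{[3]}$ commute and are continuous on the Cantor space $\pow$. Let $\Ed$ be the equivalence relation that they generate. Let $\mathcal K$ be the set of compact $K\subseteq\pow$ closed under both maps; it is a compact space in the Vietoris topology. Call a Borel equivalence relation \emph{essentially treeable} if it is Borel reducible to the connectedness relation of an acyclic Borel graph. The relation $E_1$ is an example.

\begin{theorem}\label{t:main}
The set $\{K\in\mathcal K:\Ed|_K\text{ is hypersmooth}\}$ is $\bS^1_2$-complete. More generally, so is $\{K\in\mathcal K:\Ed|_K\leq_B F\}$, for every essentially treeable Borel equivalence relation $F$ with $E_1\leq_B F$.

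Consequently, no family given by a $\bS^1_2$ set of Borel codes is a basis for the non-hypersmooth Borel equivalence relations. In particular, there is no countable basis.
\end{theorem}

\begin{theorem}\label{t:effective}
\leavevmode
\begin{enumerate}
\item Some hypersmooth $\Delta^1_1$ equivalence relation has no $\Delta^1_1$ reduction to $E_1$.
\item There are a Borel equivalence relation $E$ and an $E$-invariant Borel map into $\baire$ such that $E$ is hypersmooth on each fiber of the map, but $E$ is not hypersmooth. Moreover, $E$ has a $\sigma(\bS^1_1)$-measurable reduction to $E_1$.
\end{enumerate}
\end{theorem}

The relations in these theorems have uncountable classes, and we do not decide the hyperfinite case.

Our method is the one by which Todor\v{c}evi\'c and Vidny\'anszky \cite{TV} showed that having finite Borel chromatic number is $\bS^1_2$-complete. They start from the shift graph on the space $\ram$ of infinite subsets of $\N$. It has no finite Borel coloring, by the Galvin--Prikry theorem, while its non-dominating subsets have one, by a result of Di Prisco and Todor\v{c}evi\'c \cite{DT}. A diagonal argument turns this contrast into $\bS^1_2$-hardness. The following is the property that we need in place of the result of \cite{DT}. For $p\in\baire$ let
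\[D_p=\{x\in\ram:x(n)\leq p(n)\text{ for infinitely many }n\}.\]

\begin{definition}\label{d:nd}
A Borel equivalence relation $E$ on $\ram$ is \emph{hypersmooth on non-dominating sets} if there is a Borel map $\rho:\baire\times\ram\to(2^\N)^\N$ such that, for every $p$, the map $\rho(p,\cdot)$ reduces $E|_{D_p}$ to $E_1$.
\end{definition}

\begin{theorem}\label{t:nd}
The restriction of $\Ed$ to $\ram$ is hypersmooth on non-dominating sets.
\end{theorem}

This is the main new ingredient, and it is the reason for working with dilations. If we count the elements of $x$ below a large threshold, then passing to $x^{[2]}$ or $x^{[3]}$ divides the count by $2$ or by $3$, up to rounding. On a logarithmic scale we see an irrational rotation, and its return times break the symmetry in both directions at once. A bound $p$ says how to choose the thresholds.

In Section \ref{s:prel} we fix notation and list the facts that we quote. In Section \ref{s:general} we adapt the argument of \cite{TV} to relations as in Definition \ref{d:nd}. Section \ref{s:dil} treats $\Ed$ and contains the proofs of the three theorems above. In Section \ref{s:open} we return to hyperfiniteness and ask some questions.

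\section{Preliminaries and notations}\label{s:prel}

Sequences of natural numbers are indexed by the positive integers, and $z|_k=(z(1),\dots,z(k))$. An element of $\ram$ is identified with its increasing enumeration, so that $\ram$ is a closed subset of $\baire$. Subscripts denote sections of subsets of products. We fix recursive homeomorphisms $\langle\cdot,\dots,\cdot\rangle$ from the finite powers of $\baire$ onto $\baire$. Eventual equality on $Z^\N$ is Borel reducible to $E_1$ for every Polish space $Z$, and we use this without comment. A set is \emph{$\bS^1_2$-complete} if it is $\bS^1_2$ and every $\bS^1_2$ subset of $\baire$ is a continuous preimage of it.

For $v=(i,j)\in\N^2$ put $d(v)=2^i3^j$ and $v\cdot x=x^{[d(v)]}$. Since $(x^{[d]})^{[e]}=x^{[de]}$, this is an action of the monoid $\N^2$ on $\pow$, and
\[x\,\Ed\,y\iff u\cdot x=v\cdot y\text{ for some }u,v\in\N^2 .\]
The finite sets form a single class. For integers $a\leq b$, the set of pairs of integers between $a$ and $b$ is denoted by $[a,b]^2$.

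For a tree $T\subseteq\N^{<\N}$, let $[T]$ be the set of its infinite branches. For $x\in\ram$ let
\[T_{\leq x}=\{\tau\in T:\tau(n)\leq x(n)\text{ for all }n\leq|\tau|\}.\]
This tree is finitely branching. The next definition is a dilation-invariant variant of a construction in \cite{TV}:
\[B(T)=\{x\in\ram:T_{\leq x^{[d]}}\text{ is finite for every }d\geq1\}.\]
The relation $x\in B(T)$ is $\Pi^0_2$, and $B(T)$ is closed under dilations.

\begin{lemma}\label{l:BT}
If $T$ is well-founded, then $B(T)=\ram$. If $p\in[T]$, then $B(T)\subseteq D_p$.
\end{lemma}

\begin{proof}
The first statement is K\"onig's lemma. If $x\notin D_p$, then $p(n)\leq x(n)$ for all but finitely many $n$. Hence for a large enough $d$ we have $p(n)\leq x(dn)$ for all $n$. So $p$ is a branch of $T_{\leq x^{[d]}}$ and $x\notin B(T)$.
\end{proof}

We need two classical theorems.

\begin{fact}\label{f:classical}
\leavevmode
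\begin{enumerate}
\item (Jankov, von Neumann; \cite[18.1]{Ke}) Every analytic subset of a product of two Polish spaces has a $\sigma(\bS^1_1)$-measurable uniformization.
\item (Galvin--Prikry, Silver; \cite[19.D and 29.B]{Ke}) If a map from $\ram$ to a finite set is $\sigma(\bS^1_1)$-measurable, then it is constant on the infinite subsets of some $H\in\ram$.
\end{enumerate}
\end{fact}

We also use the following standard results of the effective theory, and their relativizations; see \cite[3H and 4D]{Mo}, \cite{CY}, or the summary in \cite[Section 2]{TV}. As usual, $\omega_1^r$ is the least ordinal that is not recursive in $r$.

\begin{fact}\label{f:eff}
Let $Z$ be a recursively presented Polish space and let $P\subseteq Z\times\baire$ be $\Pi^1_1$.
\begin{enumerate}
\item\label{f:kleene} The set $\{z:(\exists y\in\Delta^1_1(z))\,(z,y)\in P\}$ is $\Pi^1_1$.
\item\label{f:unif} If $G\subseteq Z$ is Borel, $q$ is a real, and $P_z$ has an element in $\Delta^1_1(q,z)$ for every $z\in G$, then there is a Borel map on $G$ whose graph is contained in $P$.
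\item\label{f:L} Every nonempty $\Pi^1_1(s)$ set of reals has an element $u\in L_\xi[s]$ for some $\xi<\omega_1$. For such $u$ and $\xi$ we have $u\in\Delta^1_1(s,r)$ whenever $\omega_1^{s,r}>\xi$.
\item\label{f:basis} If $\omega_1^r<\omega_1^{r,q}$, then every nonempty $\Sigma^1_1(r)$ set of reals has an element in $\Delta^1_1(r,q)$.
\item\label{f:codes} There is a $\Pi^1_1$ set of codes $e\in\baire$ for the Borel maps $\varphi_e:Z\to\baire$ such that, on this set, the relation $\varphi_e(z)=y$ agrees with a $\Sigma^1_1$ relation. A map is $\Delta^1_1(q)$ if and only if it has a code in $\Delta^1_1(q)$.
\end{enumerate}
\end{fact}

\section{General results}\label{s:general}

In this section $E$ is a Borel equivalence relation on $\ram$ and $F$ is a Borel equivalence relation with $E\not\leq_B F$. Replacing $F$ by a bireducible relation, we assume that it lives on $\baire$.

\begin{theorem}\label{t:general}
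Suppose that $E$ is hypersmooth on non-dominating sets, and let $A\subseteq\baire$ be $\bS^1_2$. There are a closed set $G\subseteq\baire\times\baire$ and a continuous assignment $(s,z)\mapsto T_{s,z}$ of trees, with $T_{s,z}$ ill-founded for all $(s,z)\in G$, such that the following holds. Define $E^s$ on $\{(z,x):z\in G_s,\ x\in B(T_{s,z})\}$ by
\[(z,x)\,E^s\,(z',x')\iff z=z'\text{ and }xEx'.\]
If $s\in A$, then $E^s$ is hypersmooth. If $s\notin A$, then $E^s\not\leq_B F$.
\end{theorem}

The argument is that of \cite[Lemma 3.1 and Theorem 1.6]{TV}; a general criterion of this type for Borel homomorphisms is given in \cite{FSV}. We include the proof because we need the gap between the two alternatives, as well as the closedness of $G$ and the continuity of the trees.

Fix a real relative to which $E$ and $F$ are $\Delta^1_1$ and $A$ is $\Sigma^1_2$. All effective notions in this section are relativized to it. For a tree $T$ and a real $q$, let $W(T,q)$ be the statement that some $\Delta^1_1(q)$ map $\ram\to\baire$ reduces $E|_{B(T)}$ to $F$. By Fact \ref{f:eff}\eqref{f:codes}, the statement that $e$ codes a map with this property is $\Pi^1_1$ in $(e,T)$. So $W$ is $\Pi^1_1$, by Fact \ref{f:eff}\eqref{f:kleene}. If $T$ is well-founded, then $B(T)=\ram$, and therefore $W(T,q)$ fails for every $q$.

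\begin{lemma}\label{l:diag}
Let $G'\subseteq(\baire)^3$ be $\Pi^0_1$. There is a recursive assignment $(s,r)\mapsto T'_{s,r}$ of trees such that, whenever $G'_{s,r}\neq\emptyset$, the tree $T'_{s,r}$ is ill-founded and $W(T'_{s,r},\langle s,r,t\rangle)$ fails for some $t\in G'_{s,r}$.
\end{lemma}

\begin{proof}
Let $U\subseteq\N\times\N\times(\baire)^2$ be a $\Sigma^1_1$ set whose sections $U_n$ are all the $\Sigma^1_1$ subsets of $\N\times(\baire)^2$. Choose a recursive assignment of trees such that $T^n_{s,r}$ is ill-founded if and only if $(n,n,s,r)\in U$. The set
\[V=\{(n,s,r):(\exists t\in G'_{s,r})\ \neg W(T^n_{s,r},\langle s,r,t\rangle)\}\]
is $\Sigma^1_1$, so $V=U_{n_0}$ for some $n_0$. Put $T'_{s,r}=T^{n_0}_{s,r}$. Then
\begin{equation}\label{e:diag}
T'_{s,r}\text{ is ill-founded}\iff(n_0,s,r)\in V.
\end{equation}
Suppose that $G'_{s,r}\neq\emptyset$. If $T'_{s,r}$ were well-founded, then any $t\in G'_{s,r}$ would witness $(n_0,s,r)\in V$, contradicting \eqref{e:diag}. So both sides of \eqref{e:diag} are true, which is what we claimed.
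\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Write $A=\{s:(\exists u)\,(s,u)\in P\}$, where $P$ is $\Pi^1_1$. The set
\[S=\{(s,r):(\exists u\in\Delta^1_1(s,r))\,(s,u)\in P\}\]
is $\Pi^1_1$. Thus there is a $\Pi^0_1$ set $G'$ such that $(s,r)\notin S\iff G'_{s,r}\neq\emptyset$. Apply Lemma \ref{l:diag} to $G'$, and let
\[G=\{(s,\langle r,t\rangle):(s,r,t)\in G'\},\qquad T_{s,\langle r,t\rangle}=T'_{s,r}.\]
The trees indexed by elements of $G$ are ill-founded.

Assume first that $s\notin A$, and suppose that $\varphi$ is a Borel reduction of $E^s$ to $F$. Extend $\varphi$ to a Borel map on $\baire\times\ram$, and pick $r$ such that this map is $\Delta^1_1(r)$. As $P_s=\emptyset$, we have $(s,r)\notin S$, so $G'_{s,r}\neq\emptyset$. For every $t\in G'_{s,r}$, the map $x\mapsto\varphi(\langle r,t\rangle,x)$ is $\Delta^1_1(r,t)$ and reduces $E|_{B(T'_{s,r})}$ to $F$. This contradicts Lemma \ref{l:diag}.

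Now assume that $s\in A$. Take $u\in P_s$ and $\xi<\omega_1$ as in Fact \ref{f:eff}\eqref{f:L}, and a real $q$ with $\omega_1^q>\xi$. Let $\langle r,t\rangle\in G_s$. Then $(s,r)\notin S$, so $u\notin\Delta^1_1(s,r)$, and hence
\[\omega_1^{s,r}\leq\xi<\omega_1^{q,s,r}.\]
The set $[T'_{s,r}]$ is nonempty and $\Pi^0_1(s,r)$. By Fact \ref{f:eff}\eqref{f:basis}, it has an element in $\Delta^1_1(q,s,r)$. Therefore Fact \ref{f:eff}\eqref{f:unif} gives a Borel map $z\mapsto p_z$ on $G_s$ with $p_z\in[T_{s,z}]$. By Lemma \ref{l:BT} we have $B(T_{s,z})\subseteq D_{p_z}$. So, with $\rho$ as in Definition \ref{d:nd}, the map
\begin{equation}\label{e:red}
(z,x)\mapsto\big((z,\rho(p_z,x)(m))\big)_{m}
\end{equation}
is a Borel reduction of $E^s$ to eventual equality.
\end{proof}

\section{Consequences for dilations}\label{s:dil}

We check that Theorem \ref{t:general} applies to $\Ed$, and then pass from the relations $E^s$ to compact sets.

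The first lemma supplies the negative half of the hypothesis. The use of a cohomological obstruction for commuting functions on $\ram$ is due to \cite{BILV}. We claim no novelty for that idea, but we need it for our action and for all essentially treeable targets.

\begin{lemma}\label{l:notree}
The relation $\Ed|_{\ram}$ is not essentially treeable. In particular, it is not hypersmooth.
\end{lemma}

\begin{proof}
We begin with the second sentence. Consider the pairs $(n,y)$ with $y\in(2^\N)^\N$ and $y(i)$ equal to the zero sequence for all $i<n$. Join $(n,y)$ to $(n+1,y')$, where $y'$ is obtained from $y$ by making $y(n)$ zero as well. This Borel graph is acyclic, and $(n,y)$ and $(n',y')$ lie in the same component if and only if $yE_1y'$. So $E_1$ is essentially treeable.

Write $E=\Ed|_{\ram}$. If $u\cdot x=v\cdot x'$, put $\kappa(x,x')=u-v\bmod 2\in(\Z/2)^2$. This is well defined, since for an infinite $x$ the sets $u\cdot x$ are pairwise distinct. The map $\kappa$ is Borel and $\kappa(x,x')+\kappa(x',x'')=\kappa(x,x'')$. Let $Q=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ be the quaternion group. Let $\pi:Q\to(\Z/2)^2$ be the homomorphism with $\pi(\mathbf i)=(1,0)$ and $\pi(\mathbf j)=(0,1)$, and let $\sigma$ be any right inverse of the map $\pi$.

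Suppose that $\varphi:\ram\to Y$ is a Borel reduction of $E$ to the connectedness relation $F$ of an acyclic Borel graph on a Polish space $Y$. Let $Y'$ be the union of the components that meet the range of $\varphi$. By Fact \ref{f:classical}(1), there is a $\sigma(\bS^1_1)$-measurable map $\psi:Y'\to\ram$ with $\varphi(\psi(y))Fy$ for all $y\in Y'$. Then $yFy'$ implies $\psi(y)E\psi(y')$, and $xE\psi(\varphi(x))$ for every $x$.

Fix a Borel linear order of $Y$. For every edge $y<y'$ in $Y'$ let
\[c(y,y')=\sigma\big(\kappa(\psi(y),\psi(y'))\big),\qquad c(y',y)=c(y,y')^{-1}.\]
Extend $c$ to $F|_{Y'}$ by multiplying along paths. As the graph is acyclic, we get $c(y,y')c(y',y'')=c(y,y'')$. Also $\pi(c(y,y'))=\kappa(\psi(y),\psi(y'))$, since this holds on edges. Finally, for $xEx'$ define
\[\hat c(x,x')=\gamma(x)\,c(\varphi(x),\varphi(x'))\,\gamma(x')^{-1},\quad\text{where }\gamma(x)=\sigma\big(\kappa(x,\psi(\varphi(x)))\big).\]
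Then $\hat c(x,x')\hat c(x',x'')=\hat c(x,x'')$ and $\pi\circ\hat c=\kappa$.

Let $c_2(x)=\hat c(x,x^{[2]})\in\{\pm\mathbf i\}$ and $c_3(x)=\hat c(x,x^{[3]})\in\{\pm\mathbf j\}$. The path from $\varphi(x)$ to $\varphi(x^{[2]})$ is unique, so it is a Borel function of $x$. The value $c_2(x)$ is a Borel function of $x$ and of the values of $\psi$ along this path. Hence $c_2$ is $\sigma(\bS^1_1)$-measurable, and so is $c_3$. By Fact \ref{f:classical}(2), both are constant on the infinite subsets of some $H$. These subsets include $H^{[2]}$ and $H^{[3]}$, so
\[c_2(H)c_3(H)=c_2(H)c_3(H^{[2]})=\hat c(H,H^{[6]})=c_3(H)c_2(H^{[3]})=c_3(H)c_2(H).\]
This is impossible, because $\pm\mathbf i$ and $\pm\mathbf j$ do not commute.
\end{proof}

We turn to Theorem \ref{t:nd}. For $\theta\in\N$ let $N_\theta(x)=|x\cap[0,\theta]|$. Then
\begin{equation}\label{e:count}
N_\theta(v\cdot x)=\lfloor N_\theta(x)/d(v)\rfloor .
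\end{equation}
We want to use this number to move $x$ forward in such a way that nearby points land in the same place. The next lemma gives six rules for doing this, at least one of which works when the count is large. What matters is that the number of rules does not depend on the scale.

\begin{lemma}\label{l:rules}
For every $r\geq1$ there are $R,M\in\N$ and maps $w_0,\dots,w_5:\N\to[0,R]^2$ with the following property. For every $N\geq M$ there is $k<6$ such that
\[v+w_k(\lfloor N/d(v)\rfloor)=w_k(N)\qquad\text{for all }v\in[0,r]^2.\]
\end{lemma}

\begin{proof}
Let $\alpha=\log_32$, which is irrational, and let $\|\cdot\|$ denote the distance to the nearest integer. Put $\delta=\min\{\|i\alpha\|:1\leq i\leq r\}$. Choose three disjoint nonempty open intervals $I_0,I_1,I_2\subseteq(0,\delta)$ whose six endpoints lie in distinct cosets of $\Z+\alpha\Z$. We regard them as arcs of $\mathbb R/\Z$. As the rotation by $\alpha$ is minimal, there is $L$ such that, for every real $t$ and every $l<3$, some $i$ with $0\leq i<L$ satisfies $t-i\alpha\in I_l$. Let $i_l(t)$ be the least such $i$. For $e<2$ let $j_{l,e}(t)\in\{0,\dots,2r-1\}$ be the residue of
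\[\lfloor t-i_l(t)\alpha\rfloor-er\]
modulo $2r$. The six maps are indexed by the pairs $(l,e)$, and are given by $w_{l,e}(0)=(0,0)$ and
\[w_{l,e}(N)=\big(i_l(\log_3N),\,j_{l,e}(\log_3N)\big)\qquad(N\geq1).\]
Put $R=\max\{L,2r\}$. Choose $\varepsilon>0$ such that $\|a-a'-i\alpha\|>2\varepsilon$ whenever $a\neq a'$ are among the six endpoints and $|i|<L$. Choose $M\geq6^r$ so large that for all $N\geq M$ and $v\in[0,r]^2$,
\begin{equation}\label{e:error}
0\leq\log_3(N/d(v))-\log_3\lfloor N/d(v)\rfloor<\varepsilon .
\end{equation}

Let $N\geq M$ and $t=\log_3N$. By the choice of $\delta$, at most one of the points $t-i\alpha$ with $0\leq i\leq r$ lies in the arc $(0,\delta)$. By the choice of $\varepsilon$, at most one of the six endpoints is within distance $\varepsilon$ of the set $\{t-i\alpha:0\leq i<L\}$. Each of these two exceptions concerns at most one of the three arcs. So there is $l<3$ such that
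\begin{enumerate}
\item[(a)] $i_l(t)>r$, and
\item[(b)] the points $t-i\alpha$ with $0\leq i<L$ are at distance more than $\varepsilon$ from both endpoints of $I_l$.
\end{enumerate}
The residues $j_{l,0}(t)$ and $j_{l,1}(t)$ differ by $r$, so we can choose $e<2$ with $j_{l,e}(t)\geq r$. Write $(i,j)=w_{l,e}(N)$.

Let $v=(i_0,j_0)\in[0,r]^2$ and $t'=\log_3\lfloor N/d(v)\rfloor$. By \eqref{e:error}, we have $t'=t-i_0\alpha-j_0-\eta$ with $0\leq\eta<\varepsilon$. By (a), $i-i_0>0$. By (b), for $0\leq i'\leq i-i_0$,
\[t'-i'\alpha\in I_l\iff t-(i_0+i')\alpha\in I_l\iff i_0+i'=i.\]
Hence $i_l(t')=i-i_0$. Furthermore,
\[t'-(i-i_0)\alpha=(t-i\alpha)-j_0-\eta .\]
The fractional part of $t-i\alpha$ lies in $I_l\subseteq(0,1)$, and by (b) it stays in $I_l$ when $\eta$ is subtracted. So the integer part of the left side is $\lfloor t-i\alpha\rfloor-j_0$. Thus $j_{l,e}(t')\equiv j-j_0\pmod{2r}$. Since $0\leq j-j_0<2r$, the two numbers are equal. We have shown that $w_{l,e}(\lfloor N/d(v)\rfloor)=(i,j)-v$.
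\end{proof}

We now apply these rules at growing scales. The last step, in which one of finitely many rules succeeds at infinitely many scales, is borrowed from the proof by Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST} that finite Borel asymptotic dimension implies hyperfiniteness.

\begin{proof}[Proof of Theorem \ref{t:nd}]
Let $b_0=0$. Given $b_m$, apply Lemma \ref{l:rules} to $r_m=b_m+2m+1$ to obtain $R_m$, $M_m$ and maps $w_{m,k}$ for $k<6$. Then let $b_{m+1}=b_m+m+R_m$. We may assume that $M_0<M_1<\dots$.

Fix $p\in\baire$ and let $\theta_m=\max\{p(n):n\leq M_{m+1}\}$. For $k<6$ define maps from $\ram$ to itself by
\begin{align*}
f_{m,k}(x)&=w_{m,k}(N_{\theta_m}(x))\cdot x,\\
g_{0,k}(x)&=x,\qquad g_{m+1,k}(x)=f_{m,k}\big((m,m)\cdot g_{m,k}(x)\big).
\end{align*}
By induction, $g_{m,k}(x)=v\cdot x$ for some $v\in[0,b_m]^2$. For $c\leq m$ let
\[X_{m,c}(x)=\{v\cdot x:v\in[m-c,\,b_m+m+c]^2\}.\]
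Thus $(m,m)\cdot g_{m,k}(x)\in X_{m,0}(x)$. Let $Y_k$ be the set of those $x$ such that, for every $c$, the map $f_{m,k}$ is constant on $X_{m,c}(x)$ for infinitely many $m\geq c$. We verify three claims.

\smallskip
\emph{Claim 1. Each $Y_k$ is $\Ed$-invariant.}
Suppose that $u\cdot x=u'\cdot y$ with $u,u'\in[0,c_0]^2$. If both coordinates of $v$ are at least $c_0$, then $v\cdot y=(v-u'+u)\cdot x$. Consequently,
\begin{equation}\label{e:box}
X_{m,c}(y)\subseteq X_{m,c+c_0}(x)\qquad\text{for }m\geq c+c_0.
\end{equation}
So $x\in Y_k$ implies $y\in Y_k$.

\smallskip
\emph{Claim 2. For $x\in Y_k$, we have $x\,\Ed\,y$ if and only if $g_{m,k}(x)=g_{m,k}(y)$ for all large $m$.}
The implication from right to left is clear. Conversely, take $c_0$ as in Claim 1, and $m\geq c_0$ such that $f_{m,k}$ is constant on $X_{m,c_0}(x)$. By \eqref{e:box}, this set contains both $(m,m)\cdot g_{m,k}(x)$ and $(m,m)\cdot g_{m,k}(y)$. Hence $g_{m+1,k}(x)=g_{m+1,k}(y)$. By the recursive definition, equality persists at all later stages.

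\smallskip
\emph{Claim 3. $D_p\subseteq Y_0\cup\dots\cup Y_5$.}
Let $x\in D_p$. For infinitely many $m$ there is $n\in[M_m,M_{m+1})$ with $x(n)\leq p(n)$. For such an $m$ we have $x(M_m)\leq x(n)\leq\theta_m$, that is, $N_{\theta_m}(x)\geq M_m$. By \eqref{e:count} and Lemma \ref{l:rules}, there is $k<6$ such that for all $v\in[0,r_m]^2$,
\[f_{m,k}(v\cdot x)=\big(v+w_{m,k}(\lfloor N_{\theta_m}(x)/d(v)\rfloor)\big)\cdot x=f_{m,k}(x).\]
In particular, $f_{m,k}$ is constant on $X_{m,c}(x)$ for every $c\leq m$. The same $k$ occurs for infinitely many $m$, and then $x\in Y_k$.

\smallskip
Let $k(x)$ be the least $k$ with $x\in Y_k$, or $0$ if there is none. By the three claims,
\[x\mapsto\big((k(x),g_{m,k(x)}(x))\big)_m\]
reduces $\Ed|_{D_p}$ to eventual equality. All the sets and maps involved are Borel in the pair $(p,x)$.
\end{proof}

It remains to replace the relations of Theorem \ref{t:general} by restrictions of $\Ed$ to compact sets. As in \cite[Lemma 4.2]{TV}, we write witnesses for membership into the elements of the set. Here the coding has to commute with dilations and has to produce increasing sequences. This is possible because the dilates $x^{[n]}$ increase pointwise with $n$.

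\begin{lemma}\label{l:compact}
Let $G\subseteq\baire\times\baire$ be closed and let $(s,z)\mapsto T_{s,z}$ be continuous. Define $E^s$ as in Theorem \ref{t:general}, for $E=\Ed|_{\ram}$. There is a continuous map $s\mapsto K_s$ from $\baire$ to $\mathcal K$ such that $E^s$ is Borel isomorphic to the restriction of $\Ed$ to $K_s\cap\ram$.
\end{lemma}

\begin{proof}
Fix an injection $\#:\N^{<\N}\to\N$ such that $\#\tau\leq\#\tau'$ whenever $\tau'$ extends $\tau$. For $(s,z)\in G$ and $x\in B(T_{s,z})$, let $h_n$ be the least $l$ such that $(T_{s,z})_{\leq x^{[n]}}$ has no node of length $l$. Define $y=\iota_s(z,x)$ by
\[y(n)=2^{x(n)}\,3^{h_n}\,5^{\#(z|_{x(n)})}.\]
The first exponent is strictly increasing in $n$ and the other two are nondecreasing, so $y\in\ram$. Since $(x^{[d]})^{[n]}=x^{[dn]}$, we have
\[\iota_s(z,x)^{[d]}=\iota_s(z,x^{[d]}).\]
The map $\iota_s$ is Borel and injective, as both $x$ and $z$ can be read off from $y$. It follows that $\iota_s(z,x)\,\Ed\,\iota_s(z',x')$ if and only if $z=z'$ and $x\,\Ed\,x'$. Thus $\iota_s$ is a Borel isomorphism of $E^s$ with $\Ed|_{C_s}$, where
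\[C=\{(s,\iota_s(z,x)):(s,z)\in G,\ x\in B(T_{s,z})\}.\]

The set $C$ is closed in $\baire\times\ram$. Indeed, suppose that $(s_i,\iota_{s_i}(z_i,x_i))$ converges to $(s,y)$. The exponents of $2$ and $5$ show that $x_i$ converges to some $x\in\ram$ and that $z_i$ converges to some $z$. Then $(s,z)\in G$. For fixed $n$ and $l$, the statement $h_n=l$ depends on finitely many values of $x$ and on whether finitely many nodes belong to $T_{s,z}$. So it passes to the limit. Hence $x\in B(T_{s,z})$ and $y=\iota_s(z,x)$.

Let $\mathcal T_s$ consist of the finite sets $a$ for which there is $(s',y)\in C$ such that $a$ is an initial segment of $y$, and $s'$ agrees with $s$ in the first $|a|$ places. This family is closed under initial segments. It is also closed under dilations, because $(s',y^{[d]})\in C$, the set $a^{[d]}$ is an initial segment of $y^{[d]}$, and $|a^{[d]}|\leq|a|$. Put
\[K_s=\{y\subseteq\N:y\cap[0,k)\in\mathcal T_s\text{ for all }k\}.\]
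This is a compact set. Its finite elements are the members of $\mathcal T_s$, and, since $C$ is closed, its infinite elements are the members of $C_s$. So $K_s\in\mathcal K$. Finally, $\{y\cap[0,k):y\in K_s\}$ is the set of members of $\mathcal T_s$ contained in $[0,k)$, which depends only on $s|_k$. Therefore $s\mapsto K_s$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $F$ be essentially treeable with $E_1\leq_BF$; the first statement is the case $F=E_1$. The statement that a real codes a Borel map which reduces $\Ed|_K$ to $F$ is $\bP^1_1$ in the real and $K$. So $\{K\in\mathcal K:\Ed|_K\leq_BF\}$ is $\bS^1_2$.

Let $A\subseteq\baire$ be $\bS^1_2$. By Theorem \ref{t:nd} and Lemma \ref{l:notree}, we may apply Theorem \ref{t:general} to $\Ed|_{\ram}$, $F$ and $A$. Let $s\mapsto K_s$ be the map that Lemma \ref{l:compact} then provides. The relation $\Ed|_{K_s}$ consists of a copy of $E^s$ and at most one further class, made up of finite sets. If $s\in A$, it is therefore hypersmooth, and so reducible to $F$. If $s\notin A$, it is not reducible to $F$, since $E^s$ is not. This proves completeness.

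Suppose now that a $\bS^1_2$ set of Borel codes describes a basis $\mathcal B$ for the non-hypersmooth relations. That is, the members of $\mathcal B$ are not hypersmooth, and every non-hypersmooth Borel equivalence relation lies above one of them in $\leq_B$. Then $\Ed|_K$ fails to be hypersmooth if and only if there are a code for a member of $\mathcal B$ and a code for a reduction of this member to $\Ed|_K$. This is a $\bS^1_2$ condition on $K$. So a $\bS^1_2$-complete set would be $\bP^1_2$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:effective}]
Let $E=\Ed|_{\ram}$ and let $F$ be a $\Delta^1_1$ copy of $E_1$ on $\baire$. Both are $\Delta^1_1$, so no parameter is needed in Lemma \ref{l:diag}.

(1) Apply Lemma \ref{l:diag} to $G'=(\baire)^3$, and take $s$ and $r$ to be recursive. We get a recursive ill-founded tree $T$ such that $E|_{B(T)}$ has no $\Delta^1_1$ reduction to $E_1$. By Lemma \ref{l:BT} and Theorem \ref{t:nd}, $E|_{B(T)}$ is hypersmooth. Extending it by equality outside the $\Pi^0_2$ set $B(T)$ gives the required relation on $\ram$.

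(2) Apply Theorem \ref{t:general} with $A=\emptyset$ and fix any $s$. The relation $E^s$ is not hypersmooth, and the map $(z,x)\mapsto z$ is $E^s$-invariant. For $z\in G_s$ the tree $T_{s,z}$ is ill-founded, so the fiber over $z$ is hypersmooth. By Fact \ref{f:classical}(1), a branch $p_z\in[T_{s,z}]$ can be chosen $\sigma(\bS^1_1)$-measurably in $z\in G_s$. With this choice, \eqref{e:red} defines a $\sigma(\bS^1_1)$-measurable reduction of $E^s$ to eventual equality.
\end{proof}

\section{Relation to hyperfiniteness and open problems}\label{s:open}

It is unknown whether a countable Borel equivalence relation that is hyperfinite almost everywhere, with respect to every Borel probability measure, must be hyperfinite. For hypersmoothness, the corresponding implication fails for $\Ed$, and neither measure nor category can detect the failure.

\begin{remark}
Every Borel probability measure on $\ram$ concentrates on a $\sigma$-compact set, and hence on some $D_p$. Moreover, for each $x$ the set $\{p:x\in D_p\}$ is comeager. By the Kuratowski--Ulam theorem, for every Polish topology on $\ram$ with the usual Borel sets, some $D_p$ is comeager. So Theorem \ref{t:nd} shows that $\Ed|_{\ram}$ is hypersmooth on a conull set for every measure, and on a comeager set for every such topology.
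\end{remark}

Our proof of Lemma \ref{l:notree} needs all the infinite subsets of a homogeneous set, and on these the classes of $\Ed$ are not all countable. Following a suggestion made in \cite{BILV} for the example there, one may look for countable restrictions that keep the obstruction.

\begin{question}\label{q:countable}
Let $B\subseteq\ram$ be a Borel set such that $\Ed|_B$ has countable classes. Is $\Ed|_B$ hyperfinite?
\end{question}

A negative answer would settle the countable case of Question \ref{q:main}(1). Indeed, the extension of $\Ed|_B$ by equality is hypersmooth on non-dominating sets, so Theorem \ref{t:general} would apply to it with $F=E_0$. The resulting relations $E^s$ have countable classes, and they would be hyperfinite exactly when $s\in A$.

The proof of Theorem \ref{t:main} uses only that $E_1\leq_BF$ and $\Ed|_{\ram}\not\leq_BF$. It gives no information about larger targets. For instance, $\Ed$ is a $K_\sigma$ relation, so all of its restrictions are reducible to a universal $K_\sigma$ equivalence relation.

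\begin{question}
For which Borel equivalence relations $F$ with $E_1\leq_BF$ is Borel reducibility to $F$ a $\bS^1_2$-complete property? Is this the case for a universal $K_\sigma$ equivalence relation?
\end{question}

\end{document}
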